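# Unweighted Sobolev metrics on the space of immersed surfaces are complete

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the constant-coefficient, reparametrization-invariant Sobolev metric of any order $k\ge3$ on immersions of a closed surface or closed 3-manifold into $\mathbb R^d$ is metrically and geodesically complete and has minimizing geodesics. This proves Mumford's completeness conjecture in these dimensions with no curvature weights. For every dimension $m$, every real order $k>m/2+1$ and every target of bounded geometry, we obtain the same conclusions with an explicit mean-curvature weight, as conjectured by Bauer, Maor and Wirth. Finally, the metric defined by $(1+\Delta)^k$ alone is metrically incomplete on surfaces for every $k>2$.

## 1. Introduction

Let $M$ be a closed connected $m$-manifold. Let $N$ be a complete Riemannian manifold with $\dim N>m$, bounded curvature and positive injectivity radius. For real $k>m/2+1$, let $\mathrm{Imm}^k$ be the Hilbert manifold of $H^k$ immersions $f:M\to N$. Let $\mathrm{Diff}^k$ be the group of $H^k$ diffeomorphisms of $M$, or its orientation-preserving subgroup.

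An immersion induces a metric $g$, a mean curvature vector $\mathsf H$, and a connection $\nabla$ on the bundles $T^*M^{\otimes i}\otimes f^*TN$. Put $\Delta=\nabla^*\nabla$. The norms $\|\cdot\|_q$ are taken with respect to $g$, and the norms $\|\cdot\|_{H^s}$ with respect to fixed background data. For $s=j+\theta$, with $j\ge 0$ an integer and $0\le\theta<1$, set
$$
\|T\|_{s,f}^2=\sum_{i<j}\|\nabla^iT\|_2^2+\|(1+\Delta)^{\theta/2}\nabla^jT\|_2^2 .
$$
The *unweighted Sobolev metric* is $G_f(h,h)=\|h\|_{k,f}^2$. For integer $k$ it equals $\sum_{i\le k}\int|\nabla^ih|^2$.

Call a Riemannian metric on $\mathrm{Imm}^k$ **fully complete** if it is smooth, strong and $\mathrm{Diff}^k$-invariant, and has these properties:

- **(a)** It is metrically complete.
- **(b)** Geodesics exist for all time. For every $l\in[k,\infty]$, a geodesic with $H^l$ initial data is a smooth curve in $\mathrm{Imm}^l$.
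- **(c)** Any two points in the same component are joined by a minimizing geodesic.
- **(d)** The quotient distance on shape space $\mathrm{Imm}^k/\mathrm{Diff}^k$ is a complete metric.
- **(e)** $\inf_{\varphi\in\mathrm{Diff}^k}\operatorname{dist}(f_1,f_2\circ\varphi)$ is attained whenever it is finite.
- **(f)** Any two points in the same component of shape space are joined by a minimizing geodesic.

### Previous results

Around 2013 Mumford conjectured that Sobolev metrics of sufficiently high order on spaces of immersions are geodesically complete; see [BMW]. For plane curves this was proved by Bruveris, Michor and Mumford [BMM]. Their result was extended to metric completeness and minimizers [Br], to manifold-valued curves at integer order [BMaM], and to Euclidean curves at fractional order [BHeM].

For $m\ge2$, the best previous result I know is due to Bauer, Maor and Wirth [BMW]. They prove (a)–(f) for surfaces in $\mathbb R^d$, integers $l\ge k\ge3$, and the weighted metric
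$$
\int_M |h|^2+|\mathsf H|^4\big(|\nabla h|^2+|\nabla^2h|^2\big)+|\nabla^kh|^2 .
$$
They leave two problems open. The first is whether the weights can be removed. The second is the conjecture that for all $m$, all $N$ of bounded geometry and all real $k>m/2+1$, some invariant mean-curvature weighted metric of order $k$ satisfies (a)–(f).

Maier [Mai] has since shown that every strong metric on a separable Hilbert manifold has a complete conformal rescaling with minimizing geodesics. He asks whether the rescaling can be made reparametrization-invariant on spaces of immersions.

### New results

**Theorem A.** *Let $m\in\{2,3\}$, $N=\mathbb R^d$, and let $k\ge3$ be real. Then the unweighted metric $\|h\|_{k,f}^2$ is fully complete. For integer $k$, so is $\sum_{i\le k}a_i\int|\nabla^ih|^2$ whenever $a_i\ge0$ and $a_0,a_k>0$.*

In both dimensions this covers every integer $k>m/2+1$.

For the rest of the paper write $k=n+\theta$ with $n=\lfloor k\rfloor$. Fix a non-integer $\kappa$ with
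$$\max(m/2+1,\;k-1/4)<\kappa<k.$$
Define
$$
\Lambda(f)=1+\mathrm{Vol}(g)+\|\mathsf H\|_{\kappa-2,f}^2\quad(m\ge2),\qquad \Lambda(f)=1+\mathrm{Vol}(g)^{-1}\quad(m=1).
$$

**Theorem B.** *For every $m\ge1$, every $N$ as above and every real $k>m/2+1$, the metric $\Lambda(f)^b\|h\|_{k,f}^2$ is fully complete for all sufficiently large $b$.*

The conjecture in [BMW] does not prescribe the form of the weight. Ours is a scalar factor, whereas their surface metric has pointwise weights. Being scalar, it also answers Maier's question for these metrics.

**Theorem C.** *For every closed surface $M$, every $d\ge3$ and every $k>2$, the metric $\int\langle(1+\Delta)^kh,h\rangle$ on $\mathrm{Imm}^k(M,\mathbb R^d)$ is metrically incomplete.*

So the use of full covariant derivatives in Theorem A is essential. For $m\ge2$, the unweighted problem remains open when $m\ge4$, when $k<3$, or when $N$ is curved.

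### Method

Maeda, Rosenberg and Torres-Ardila [MRT] build $H^s$ metrics on loop spaces from the Laplacian of the pulled-back connection. They control the dependence on the base point in two steps: the variation of $\nabla$ is a zeroth-order operator, and the variation of $(1+\Delta)^s$ is read off from the resolvent. We carry this idea over to immersions, in (8) and Lemma 4. With the Gronwall and direct-method scheme of [BMM, Br, BMW], it reduces completeness to the control of one Sobolev constant.

The main new ingredient is Proposition 1, which controls that constant without any curvature bound. It rests on the fact that, modulo a Lie derivative, the variation of $g$ involves only $\nabla^2h$. Differentiating an isoperimetric ratio at an optimal set is an idea from Hamilton's work on Ricci flow [H2].

## 2. The isoperimetric constant along a path

In this section $m\in\{2,3\}$, $N=\mathbb R^d$, all immersions are smooth, and constants depend only on $m$ and $d$. Write $|E|$ and $P(E)$ for the volume and perimeter of $E\subset M$. We use basic facts about sets of finite perimeter from [Mag].

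Put $\gamma=(m-1)/m$, $\beta=1/(2m)$, and
$$
B(g)=\sup_{|E|>0}\frac{|E|^\gamma-P(E)}{|E|^{\gamma+\beta}},\qquad r=(2B)^{-2}.
$$
Taking $E=M$ shows $B>0$. The Euclidean isoperimetric constant exceeds $1$, so a partition of unity shows that $P(E)\ge|E|^\gamma$ when $|E|$ is small, depending on $g$. Hence sets with positive quotient have volume bounded below and perimeter bounded above. By compactness in $BV$, the supremum is finite and attained. These bounds are locally uniform along a smooth path $g_t$, so $B(g_t)$ is locally Lipschitz.

By the definition of $r$,
$$
|E|^\gamma\le2P(E)\qquad\text{if }|E|\le r^m. \tag{1}
$$
Larger sets satisfy $|E|^\gamma\le|E|/r$. The coarea formula therefore gives
$$
\|u\|_{m/(m-1)}\le2\|\nabla u\|_1+r^{-1}\|u\|_1, \tag{2}
$$
and the last term can be omitted if $|\{u\ne0\}|\le r^m$.

**Proposition 1.** *Along a smooth path of immersions with velocity $h=\partial_tf$, for almost every $t$,*
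$$
\Big|\frac d{dt}\log\max(B(g_t),1)\Big|\le C\big(\|\nabla^2h\|_2+\|\nabla^3h\|_2\big).
$$

We need two lemmas.

**Lemma 2.** *Let $D$ attain $B(g)$, and write $|D|=v=\rho^m$. Then $\rho\le4r$. Every Lipschitz function $w\ge0$ satisfies*
$$
\int_{\partial^*D}w\le\int_D|\nabla w|+\rho^{-1}\int_Dw. \tag{3}
$$
*Moreover, there is $y\in\mathbb R^d$ such that $|f-y|\le C\rho$ almost everywhere on $D$ and on the reduced boundary $\partial^*D$.*

*Proof.* Let $\phi(x)=x^\gamma-Bx^{\gamma+\beta}$. Then $P(E)\ge\phi(|E|)$ for all $E$, with equality for $D$. In particular $Bv^\beta\le1$, which says $\rho\le4r$.

For Lipschitz $w$, let $a(t)=|D\cap\{w>t\}|$, and let $s(t)$ be the area of $D\cap\{w=t\}$. For almost every $t$, cutting $D$ along $\{w=t\}$ adds boundary area $s(t)$ to each of the two pieces.

Comparing $D$ with the lower piece gives
$$
P(D;\{w>t\})\le s+\phi(v)-\phi(v-a)\le s+v^\gamma-(v-a)^\gamma\le s+a/\rho .
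$$
Integration over $t>0$ proves (3).

Next use both pieces. With $x=a/v$ and $F_c(x)=x^c+(1-x)^c-1$,
$$
2s\ge\phi(a)+\phi(v-a)-\phi(v)=v^\gamma\big(F_\gamma(x)-Bv^\beta F_{\gamma+\beta}(x)\big).
$$
Since $F_{\gamma+\beta}\ge0$ and $Bv^\beta\le1$, it follows that
$$
2s\ge v^\gamma(F_\gamma-F_{\gamma+\beta})(x)\ge(1-2^{-\beta})\min(a,v-a)^\gamma .
$$
Take $w$ to be a coordinate of $f$. Then $|\nabla w|\le1$, so the monotone function $a$ satisfies $-a'\ge s\ge c\min(a,v-a)^\gamma$ almost everywhere. Hence the interval on which $0<a<v$ has length at most $Cv^{1-\gamma}=C\rho$. This gives $y$. The bound passes to $\partial^*D$, which lies in the essential closure of $D$. ∎

**Lemma 3.** *For every smooth $h:M\to\mathbb R$ there is $t_*\ge0$ with*
$$
|\{|\nabla^2h|>t_*\}|\le r^m,\qquad r\,t_*\le C\big(\|\nabla^2h\|_2+\|\nabla^3h\|_2\big).
$$

*Proof.* For $m=2$ this is Chebyshev's inequality. Let $m=3$ and $T=\nabla^2h$. Here we must use that $T$ is a Hessian.

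Let $t_*\ge0$ be minimal with the first property. We show that $r^2t_*^2\le C\int|T||\nabla T|$, using only (1). We may assume $t_*>0$. After rescaling $g$ and $h$ we may assume $r=1$ and $t_*=2$. We must bound
$$\varepsilon=\int|T||\nabla T|$$
from below, so suppose $\varepsilon\le1/64$.

The function $(|T|-2)_+$ is nonzero on a set of volume at most $1$. By (2) without its last term, $\int(|T|-2)_+\le\varepsilon$. Thus
$$
\int_F|T|\le3\qquad\text{whenever }|F|\le1. \tag{4}
$$
By the coarea formula and Sard's theorem, there is a regular value $s\in(1,2)$ of $|T|$ such that $E=\{|T|>s\}$ has $P(E)\le\varepsilon$. Also $|E|>1$ and $\int_E|\nabla T|\le\varepsilon$. For an absolute constant $a$ chosen below, set
$$
\omega=(|\nabla h|^2+a^2)^{1/2},\qquad Z=E\cap\{|\nabla h|\le a\}.
$$

*Upper bound for $|Z|$.* The field $Y=T(\nabla h)/\omega$ satisfies $|Y|\le|T|$ and
$$
\operatorname{div}Y=\frac{|T|^2+\langle\operatorname{div}T,\nabla h\rangle}{\omega}-\frac{|T(\nabla h)|^2}{\omega^3}\ \ge\ \frac{a^2|T|^2}{\omega^3}-\sqrt3\,|\nabla T|.
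$$
Integrate over $E$. The boundary term is at most $2\varepsilon$, and $a^2|T|^2/\omega^3\ge 2^{-3/2}/a$ on $Z$. Hence $|Z|\le Ca\varepsilon$.

*Lower bound for $|Z|$.* The Hessian vanishes almost everywhere on each level set of $h$, so each level set meets $E$ in a null set. We can therefore choose $c_1<c_2$ with
$$|E\cap\{h>c_1\}|=1,\qquad |E\cap\{h>c_2\}|=\tfrac12.$$
For almost every $c\in(c_1,c_2)$ consider $F_c=E\cap\{h>c\}$ and $\Sigma_c=E\cap\{h=c\}$. By (1), $P(F_c)\ge1/4$, so $\operatorname{area}(\Sigma_c)\ge1/8$.

We have $|\operatorname{div}(\nabla h/\omega)|\le C|T|/a$. The divergence theorem on $F_c$ and (4) give
$$
\int_{\Sigma_c}\frac{|\nabla h|}\omega\le\varepsilon+\frac{3C}a\le\frac1{32}\le\frac14\operatorname{area}(\Sigma_c),
$$
once $a$ is fixed large enough. Integrate in $c$. With $\Omega=E\cap\{c_1<h<c_2\}$, the coarea formula yields
$$
\int_\Omega|\nabla h|\Big(\frac{|\nabla h|}{\omega}-\frac14\Big)\le0.
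$$
The integrand is at least $a/4$ off $Z$ and at least $-a/4$ on $Z$. So $|Z|\ge|\Omega|/2=1/4$.

The two bounds give $\varepsilon\ge1/(4Ca)$. ∎

*Proof of Proposition 1.* Fix a time at which $B>1$ and $B$ is differentiable. Then $r<1$. Let $D$ be optimal at that time, with unit normal $\nu$. For a symmetric 2-tensor $\eta$, the variation of $P(D)-\phi(|D|)$ under the change of metric $\eta$, with $D$ and $\phi$ fixed, is
$$
\mathcal V(\eta)=\frac12\int_{\partial^*D}\big(\operatorname{tr}\eta-\eta(\nu,\nu)\big)-\frac12\phi'(v)\int_D\operatorname{tr}\eta .
$$
Here $|\phi'(v)|\le1/\rho$.

The quotient of the fixed set $D$ touches $B(g_t)$ from below, so
$$\dot B=-v^{-\gamma-\beta}\mathcal V(\dot g).$$
Since $D$ minimizes $P-\phi(|\cdot|)$, flowing $D$ along any smooth vector field $X$ shows that $\mathcal V(\mathcal L_Xg)=0$.

Choose $X=\sum_i(f^i-y^i)\nabla h^i$, with $y$ from Lemma 2. Since $\dot g=\sum_i(df^i\otimes dh^i+dh^i\otimes df^i)$,
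$$
\dot g=\mathcal L_Xg-2\sum_i(f^i-y^i)\nabla^2h^i. \tag{5}
$$
Apply Lemma 2 with $w=|\nabla^2h^i|$, for which $|\nabla w|\le|\nabla^3h^i|$. This gives
$$
|\dot B|\le C\rho^{1/2-m}\sum_i\Big(\rho\int_D|\nabla^3h^i|+\int_D|\nabla^2h^i|\Big).
$$
By Cauchy–Schwarz, the first term contributes at most $C\rho^{(3-m)/2}\|\nabla^3h\|_2$.

For the second term, let $t_*$ be the largest of the numbers given by Lemma 3 for the components $h^i$. Put $u=(|\nabla^2h^i|-t_*)_+$. Applying (2) without its last term to $u^{2m-2}$, and then Hölder's inequality, gives
$$\|u\|_{2m}\le Cr^{(3-m)/2}\|\nabla u\|_2.$$
Therefore
$$
\int_D|\nabla^2h^i|\le t_*\rho^m+C\rho^{m-1/2}r^{(3-m)/2}\|\nabla^3h\|_2 .
$$
Using $\rho\le4r$ and $B=\frac12r^{-1/2}$, we obtain
$$
|\dot B|/B\le C\big(rt_*+r^{(4-m)/2}\|\nabla^3h\|_2\big).
$$
Lemma 3 and $r<1$ finish the proof. ∎

## 3. The metric in low regularity

Now $m$, $N$ and $k>m/2+1$ are arbitrary. If $m\ge2$, fix $p$ with
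$$
\max(m,\,2\lfloor\kappa\rfloor-2)<p<2\kappa-2 .
$$
Then $\kappa-2>p/2-1>m/2-m/p$, so $H^{\kappa-2}\subset L^p$.

Embed $N$ isometrically in some $\mathbb R^{d'}$. Give $N\times\mathbb R^{d'}$ the direct sum of the tangent and normal connections, as in [BHM]. All our tensors are then sections of fixed bundles over $M$. Fix a smooth metric $\bar g$ on $M$ with connection $\bar\nabla$.

- If $m\ge2$, write $\nabla=\bar\nabla+\Gamma_f$. For $s\in\{\kappa,k\}$, the map $f\mapsto\Gamma_f$ is smooth from $\mathrm{Imm}^s$ to $H^{s-2}$. The part acting on $\mathbb R^{d'}$ is a smooth function of $(f,df)$ and lies in $H^{s-1}$.
- If $m=1$, trivialize $T^*M$ by the parallel unit covector. Then $\nabla=|f'|^{-1}(\partial+u)$, where $u$ is a smooth function of $(f,f')$.

Multiplication $H^a\times H^b\to H^c$ is bounded if $a+b\ge0$, $\min(a,b)\ge c$ and $a+b-c>m/2$; see [BHM]. Hence, for $s\in\{\kappa,k\}$ and $j\le n$, the operator $\nabla^j:H^s\to H^{s-j}$ depends smoothly on $f\in\mathrm{Imm}^s$.

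The next lemma is a quadratic-form version of the resolvent differentiation in [MRT, §2.5]. Related analyticity results are in [BBHM].

**Lemma 4.** *Let $q_0,q_1$ be squares of Hilbert norms equivalent to the $L^2$ and $H^1$ norms on a fixed bundle. Define $L$ by $q_1(T,V)=q_0(LT,V)$, and let $0<\vartheta<1$. Then $Q(T)=q_0(L^{\vartheta/2}T)$ is equivalent to $\|T\|_{H^\vartheta}^2$, with constants depending only on those of $q_0$ and $q_1$. As a bounded form on $H^\vartheta$, $Q$ depends analytically on $(q_0,q_1)$.*

*Proof.* By the spectral theorem,
$$
Q(T)=\frac{\sin\pi\vartheta}{\pi}\int_0^\infty\lambda^{\vartheta-2}K_\lambda(T)\,d\lambda,
$$
where
$$
K_\lambda(T)=\lambda\, q_0\big(L(\lambda+L)^{-1}T,T\big)=\min_{V\in H^1}\big(\lambda q_0(T-V)+q_1(V)\big).
$$
This is monotone and homogeneous in $(q_0,q_1)$. Comparison with the background forms proves the equivalence.

Give $L^2\times H^1$ the inner product $\lambda q_0\oplus q_1$. Let $z=(T-V,V)$ be the minimizer, so that $|z|^2=K_\lambda(T)$. Let $\Pi$ be the orthogonal projection onto $\{(-V,V):V\in H^1\}$.

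A perturbation of $(q_0,q_1)$ of relative size $\varepsilon<1$ is represented by an operator $U$, linear in the perturbation, with $\|U\|\le\varepsilon$. Completing the square shows that the new minimum is
$$
|z|^2+\sum_{j\ge0}(-1)^j\langle U(\Pi U)^jz,z\rangle .
$$
The $j$-th term is at most $\varepsilon^{j+1}K_\lambda(T)$ in absolute value. Integrating in $\lambda$ gives a norm-convergent power series for $Q$. ∎

We apply this with $q_0(T)=\|T\|_2^2$ and $q_1(T)=\|T\|_2^2+\|\nabla T\|_2^2$, so that $L=1+\Delta$. For $m\ge2$,
$$
\|\Gamma_fT\|_{L^2}\le C\|\Gamma_f\|_{L^p}\|T\|_{H^1}^{m/p}\|T\|_{L^2}^{1-m/p}.
$$
So the hypotheses of Lemma 4 hold uniformly on every set of immersions on which
$$
f(M)\text{ lies in a fixed compact set},\quad C^{-1}\bar g\le g\le C\bar g,\quad \|\Gamma_f\|_{L^p}\le C. \tag{6}
$$
For $m=1$ the last condition is not needed and is omitted. Both $q_0$ and $q_1$ depend smoothly on $f\in\mathrm{Imm}^\kappa$.

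It follows that $\|\cdot\|_{k,f}^2$ is a smooth metric on $\mathrm{Imm}^k$, and that $\Lambda$ is smooth on $\mathrm{Imm}^\kappa$. Both are invariant under smooth diffeomorphisms. By density and continuity of composition [IKT], they are invariant under $\mathrm{Diff}^k$.

Say that $g$ *has Sobolev constant* $S\ge1$ if, for all functions $u$,
$$\|u\|_{m/(m-1)}\le S(\|\nabla u\|_1+\|u\|_1).$$
Every continuous metric has some Sobolev constant, and the inequality passes to uniform limits of metrics.

**Lemma 5.** *There are $C,c$, depending only on $m,k,p$, such that if $g$ has Sobolev constant $S$, then*
$$
[h]_f:=\|h\|_\infty+\|\nabla h\|_\infty+\|\nabla^2h\|_p\le CS^c\|h\|_{k,f}.
$$
*For $m=1$, the last term of $[h]_f$ is omitted.*

*Proof.* By approximation assume that $f$ and $h$ are smooth. Let $2\le q<\infty$, $q\le\tilde q\le\infty$ and $\alpha=m(1/q-1/\tilde q)<1$. Apply the Sobolev inequality to powers of $|T|$, using $|\nabla|T||\le|\nabla T|$, and use Moser iteration when $\tilde q=\infty$. This gives the standard estimate [BCLS]
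$$
\|T\|_{\tilde q}\le CS^\alpha(\|T\|_q+\|\nabla T\|_q)^\alpha\|T\|_q^{1-\alpha}. \tag{7}
$$

Decompose $T=\nabla^nh$ into spectral pieces $T_i$ on which $4^i\le1+\Delta<4^{i+1}$. With $q=2$, (7) gives
$$\|T_i\|_{\tilde q}\le CS^\alpha2^{i(\alpha-\theta)}\|h\|_{k,f},$$
which is summable if $\alpha<\theta$. Lower derivatives of $h$ are handled by (7) directly. This proves the case $j=n$ of the following claim:

> For all $i\le j$ we have $\|\nabla^ih\|_q\le CS^c\|h\|_{k,f}$, provided $q=2$ or $0<m(1/2-1/q)<k-j$.

Estimate (7) takes the claim from $j$ to $j-1$. The cases $j=2$, $q=p$ and $j=1$, $q=\infty$ give the lemma. ∎

**Lemma 6.** *On any subset of $\mathrm{Imm}^k$ satisfying (6),*
$$
\|h\|_{H^k}\le C\|h\|_{k,f}+C(1+\|f\|_{H^k})\|h\|_{C^1}.
$$

*Proof.* By Lemma 4, $\|\nabla^nh\|_{H^\theta}\le C\|h\|_{k,f}$. Put $\sigma=k-1$ and $F=1+\|f\|_{H^k}$. We work in finitely many charts and suppress cutoffs. The symbols $u_i$ denote smooth functions of $(x,f,\partial f)$. By (6) and Moser's composition estimate, $\|u_i\|_{L^\infty}\le C$ and $\|u_i\|_{H^\sigma}\le CF$.

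For $n\ge2$, induction on $n$ shows that $\nabla^nh-u_0\partial^nh$ is a sum of terms
$$
\partial^{\alpha_1}u_1\cdots\partial^{\alpha_l}u_l\,\partial^\mu w,\qquad w\in\{h,\partial h\},\quad \textstyle\sum|\alpha_i|+|\mu|\le n-1,\quad|\mu|\le n-2.
$$
Here $u_0=1$ if $m\ge2$, and $u_0=|f'|^{-n}$ if $m=1$.

We use two standard inequalities. The fractional Leibniz rule [GO] bounds the $H^\theta$ norm of a product by a sum of Hölder products, in each of which one factor carries the $\theta$ extra derivatives. The Gagliardo–Nirenberg inequality [BM] says that
$$
\|u\|_{H^{a,2\sigma/a}}\le C\|u\|_{L^\infty}^{1-a/\sigma}\|u\|_{H^\sigma}^{a/\sigma}\qquad(0<a\le\sigma).
$$

Place each factor carrying $a$ derivatives in $L^{2\sigma/a}$, which means $L^\infty$ when $a=0$. The orders add up to at most $\sigma$, and the order on $w$ is $\tau\sigma$ for some $\tau<1$. So each Hölder product is at most
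$$
C(F\|h\|_{C^1})^{1-\tau}\|h\|_{H^k}^\tau\le\varepsilon\|h\|_{H^k}+C_\varepsilon F\|h\|_{C^1}.
$$
If $n=1$, the only remainder is $u_1h$, whose $H^\theta$ norm is at most $CF\|h\|_{C^1}$.

Finally, for $m=1$ and $\theta>0$, the Leibniz rule gives
$$
\|\partial^nh\|_{H^\theta}\le C\|u_0\partial^nh\|_{H^\theta}+C\|u_0^{-1}\|_{H^{\theta,2\sigma/\theta}}\|\partial^nh\|_{L^{2\sigma/(n-1)}}.
$$
The last term obeys the same bound as the products above, with $\tau=(n-1)/\sigma<1$. Sum over the charts and absorb $\varepsilon\|h\|_{H^k}$. ∎

Lemmas 5 and 6, applied at a single $f$, show that the metric is strong.

## 4. A completeness criterion and the proof of Theorem A

**Proposition 7.** *Let $G_f=W(f)\|\cdot\|_{k,f}^2$, where $W\ge1$ is smooth and invariant on $\mathrm{Imm}^\kappa$. Suppose that on each $G$-ball of finite radius there is a constant $C$ with $[h]_f\le C\|h\|_G$. Then $G$ is fully complete.*

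*Proof.* **Bounds on balls.** Consider paths of length less than $R$ starting at a fixed $f_0$, with velocity $h$. Constants may depend on $f_0$ and $R$. By hypothesis, $\int[h]_f\,dt\le C$. Hence $f(M)$ stays in a compact set. Since $|\dot g|\le C|\nabla h|$, the metrics $g$ stay uniformly equivalent to $\bar g$.

For $m\ge2$ put $A=\nabla df$. We have $\nabla_t\,df=\nabla h$ and
$$
[\nabla_t,\nabla]T=R^N(h,df)T+\dot\Gamma^g*T. \tag{8}
$$
Here $\dot\Gamma^g$ is the variation of the Christoffel symbols of $g$, and $*$ denotes a sum of contractions. This is the commutator formula of [MRT, §2.3], with an extra term because the domain metric moves. Since $\dot\Gamma^g$ is linear in $\nabla\dot g$,
$$
|\dot\Gamma^g|+|\nabla_tA|\le C\big(|\nabla^2h|+|A||\nabla h|+|h|\big).
$$
Gronwall's inequality bounds $\|A\|_{L^p}$, and integration then bounds $\|\Gamma_f\|_{L^p}$. So (6) holds on the ball.

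By Lemma 6, $\frac d{dt}\|f\|_{H^k}\le C(1+\|f\|_{H^k})\|h\|_G$. A second use of Gronwall's inequality gives, on every ball,
$$
\|f\|_{H^k}\le C,\qquad \|h\|_{H^k}\le C\|h\|_G. \tag{9}
$$

**(a).** A Cauchy sequence lies in one ball, together with almost minimizing paths between its terms. By (9) it converges in $H^k$. By (6) the limit is an immersion into $N$. Since $G$ is continuous, the sequence also converges in $G$-distance.

**(b).** A smooth, strong, metrically complete metric is geodesically complete [La, VIII, Prop. 6.5]. Its geodesic flow is smooth and commutes with reparametrizations. For regularity we adapt the argument of Ebin and Marsden [EM] to real exponents.

*Claim.* Let $\mathcal U$ be a reparametrization-invariant open set of vector-valued $H^k$ functions. Let $\Phi:\mathbb R\times\mathcal U\to H^k$ be smooth and equivariant. If $a\ge0$ and $u\in\mathcal U\cap H^{k+a}$, then $\Phi(t,u)$ is bounded in $H^{k+a}$, locally in $t$.

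Choose finitely many vector fields $X_i$ that include the coordinate fields on each member of a cover of $M$. Let $\varphi^i_s$ be their flows. The case $a=0$ is trivial. For $0<a<1$, the squared $H^{k+a}$ norm is equivalent to
$$
\|u\|_{H^k}^2+\sum_i\int_0^\delta\|u\circ\varphi^i_s-u\|_{H^k}^2\,s^{-1-2a}\,ds ,
$$
for any fixed small $\delta$. So the claim follows from equivariance and the local Lipschitz property of $\Phi$. To pass from $a$ to $a+1$, differentiate the equivariance:
$$X_i\Phi(t,u)=D_u\Phi(t,u)[X_iu].$$
Then apply the case $a$ to the smooth equivariant map $(t,u,v)\mapsto D_u\Phi(t,u)[v]$. This proves the claim.

Extend the geodesic flow to an open set $\mathcal U$ by a pointwise tubular retraction onto $TN\subset\mathbb R^{2d'}$. Applying the claim to the flow and all its time derivatives proves (b).

**A compactness statement.** Let $f^i:[0,1]\to\mathrm{Imm}^k$ be paths of bounded energy with a common starting point. By (9), a subsequence converges weakly in $H^1(0,1;H^k)$ and strongly in $C([0,1];H^\kappa)$. By (6), the limit $f$ is a path in $\mathrm{Imm}^k$.

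By Section 3, the following objects converge in norm, uniformly in $t$: the weights $W$, the $L^2$ forms, the forms $Q$ on $H^\theta$, and the operators $\nabla^j:H^\kappa\to H^{\kappa-j}$. In particular $\nabla^j_{f^i}\dot f^i\rightharpoonup\nabla_f^j\dot f$ in $L^2(0,1;H^{\kappa-j})$.

The energy bound makes these sequences bounded in $L^2(0,1;L^2)$ for $j<n$, and in $L^2(0,1;H^\theta)$ for $j=n$. So they converge weakly in those spaces too. Replacing the weights and forms at $f^i$ by those at $f$ changes the energy by $o(1)$. Nonnegative quadratic forms are weakly lower semicontinuous, and therefore
$$\operatorname{Energy}(f)\le\liminf_i\operatorname{Energy}(f^i).$$

**(c).** Apply the compactness statement to a minimizing sequence with fixed endpoints. An energy minimizer of a smooth strong metric is a geodesic.

**(e).** Apply it to a minimizing sequence of paths from $f_1$ to $f_2\circ\varphi_i$. By (6), the $\varphi_i$ are uniformly bi-Lipschitz. A subsequence converges uniformly to a bi-Lipschitz homeomorphism $\varphi$, and the limit path ends at $f_*=f_2\circ\varphi\in\mathrm{Imm}^k$.

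Locally there is a linear projection $\pi$ to $\mathbb R^m$ for which $\pi\circ f_2$ is an $H^k$ diffeomorphism. Then $\varphi=(\pi\circ f_2)^{-1}\circ\pi\circ f_*$ is a $C^1$ diffeomorphism, and it is of class $H^k$ by [IKT]. So $\varphi\in\mathrm{Diff}^k$ attains the infimum.

**(d) and (f).** By (e), the quotient distance separates orbits. A Cauchy sequence of orbits has a subsequence with summable consecutive distances. This lifts to a Cauchy sequence in $\mathrm{Imm}^k$, which converges by (a). A minimizing geodesic between optimal representatives projects to a minimizing geodesic in shape space. ∎

*Proof of Theorem A.* Every ball is contained in a ball centred at a smooth immersion. Since $k\ge3$, Proposition 1 bounds $B$ uniformly along all smooth paths of length less than $R$ from that centre. By (2), their endpoints have a common Sobolev constant.

Any path in $\mathrm{Imm}^k$ of length less than $R$ can be approximated by such smooth paths, with convergence of lengths and endpoints. So the same Sobolev constant works on the whole ball. Lemma 5 and Proposition 7, with $W=1$, give full completeness.

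For general coefficients $a_i$, integration by parts gives
$$\|\nabla^ih\|_2^2\le\sqrt m\,\|\nabla^{i-1}h\|_2\|\nabla^{i+1}h\|_2.$$
So the metric is equivalent to $\|h\|_{k,f}^2$ with constants independent of $f$. The bounds on balls are unchanged, and the smoothness and semicontinuity arguments apply term by term. ∎

## 5. Proof of Theorem B

The functional $\int|\mathsf H|^p$ need not be smooth in $f$, which is why $\Lambda$ is built from a Hilbert norm. The next lemma compares the two without using a Sobolev inequality. Its first step follows Hamilton's interpolation argument [H1, §12].

**Lemma 8.** *For $m\ge2$ and smooth $f$, we have $\int|\mathsf H|^p\le C\Lambda(f)$, with $C$ independent of $f$.*

*Proof.* Write $\kappa-1=J+\vartheta$, with $J\ge1$ an integer and $0<\vartheta<1$. Then $2J<p<2J+2\vartheta$. Put $T_0=df$, and for $1\le i\le J$ put
$$T_i=\nabla^{i-1}\mathsf H,\qquad I_i=\int|T_i|^{p/i}.$$
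We have $|T_0|=\sqrt m$ and $\mathsf H=\operatorname{tr}\nabla df$. Integration by parts gives
$$
\Big|\int\langle T_i,V\rangle\Big|\le C\int|T_{i-1}||\nabla V|. \tag{10}
$$
For $i<J$, take $V=|T_i|^{p/i-2}T_i$. Hölder's inequality gives $I_i^{2i}\le CI_{i-1}^{i-1}I_{i+1}^{i+1}$, where the factor $I_{i-1}^{i-1}$ is absent for $i=1$. By induction, $I_i\le CI_{i+1}$. It remains to bound $I_J$.

Put $T=T_J$, $q=p/J$ and $\mu(\tau)=|\{|T|>\tau\}|$. For $\tau\ge1$, let $v$ be the spectral projection of $T$ to $1+\Delta\le\tau^{2/J}$. With $e=\tau^{-2-2\vartheta/J}\Lambda$,
$$
\|T-v\|_2^2\le\tau^2e,\qquad\|\nabla v\|_2^2\le\tau^{2+2/J}e.
$$
Let $E=\{|v|>\tau/2\}$. Use (10) with $V=\psi(|v|/\tau)v/|v|$, where the cutoff $\psi$ vanishes on $[0,\frac12]$ and equals $1$ on $[1,\infty)$. This gives
$$
\tau\,|\{|v|>\tau\}|\le\int\langle v,V\rangle\le\int_E|T-v|+\frac C\tau\int_E|T_{J-1}||\nabla v|.
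$$

Let $s=|T_{J-1}|^{J/(J-1)}$ if $J\ge2$, and $s=0$ if $J=1$. In both cases
$$\tau^{-2+2/J}|T_{J-1}|^2\le C+(s/\tau)^2\mathbf 1_{\{s>\tau\}}.$$
By Cauchy–Schwarz,
$$
|\{|v|>\tau\}|\le Ce^{1/2}\Big(|E|+\int_{\{s>\tau\}}(s/\tau)^2\Big)^{1/2}.
$$
Chebyshev's inequality gives $\mu(2\tau)\le|\{|v|>\tau\}|+e$ and $|E|\le\mu(\tau/4)+16e$. Hence, for every $\varepsilon>0$,
$$
\mu(2\tau)\le\varepsilon\Big(\mu(\tau/4)+\int_{\{s>\tau\}}(s/\tau)^2\Big)+C_\varepsilon\tau^{-2-2\vartheta/J}\Lambda .
$$
Multiply by $\tau^{q-1}$ and integrate over $\tau\ge1$. Since $2<q<2+2\vartheta/J$ and $\int s^q\le CI_J$,
$$I_J\le C\,\mathrm{Vol}(g)+C\varepsilon I_J+C_\varepsilon\Lambda.$$
Choosing $\varepsilon$ small completes the proof. ∎

*Proof of Theorem B.* Let $m\ge2$ and let $f$ be smooth. The Hoffman–Spruck form [HS] of the Michael–Simon inequality provides $v_0,C>0$, depending only on $m$ and $N$, such that
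$$
\|u\|_{m/(m-1)}\le C\int\big(|\nabla u|+|\mathsf H|u\big)\qquad\text{if }u\ge0,\ |\operatorname{supp}u|\le v_0 .
$$
For general $u\ge0$, apply this to $(u-\tau)_+$ with $\tau=2\|u\|_1/v_0$. The remainder satisfies $\|\min(u,\tau)\|_{m/(m-1)}\le C\|u\|_1$. So the inequality holds for all $u\ge0$ after adding $C\|u\|_1$ on the right.

By Hölder's inequality,
$$
\int|\mathsf H|u\le\|\mathsf H\|_p\,\|u\|_{m/(m-1)}^{m/p}\|u\|_1^{1-m/p}.
$$
Young's inequality and Lemma 8 now show that $g$ has Sobolev constant $C\Lambda^{1/(p-m)}$. By continuity this holds for all $f\in\mathrm{Imm}^k$.

For $m=1$, the inequality $\|u\|_\infty\le\|\nabla u\|_1+\|u\|_1/\mathrm{Vol}(g)$ gives Sobolev constant $\Lambda$.

In either case Lemma 5 gives $[h]_f\le C\Lambda^{b/2}\|h\|_{k,f}$ on all of $\mathrm{Imm}^k$ when $b$ is large. Apply Proposition 7 with $W=\Lambda^b$. ∎

## 6. Proof of Theorem C

Consider the Enneper surfaces
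$$
\mathcal E_\varepsilon(z)=\operatorname{Re}\big(z^3/3-\varepsilon^2z,\ i(z^3/3+\varepsilon^2z),\ \varepsilon z^2\big)\in\mathbb R^3\subset\mathbb R^d .
$$
Their induced metrics are $(|z|^2+\varepsilon^2)^2|dz|^2$. Thus $\mathcal E_\varepsilon$ is an immersion for $\varepsilon>0$, while $\mathcal E_0$ has a single branch point at $0$.

Take any immersion of $M$ and a coordinate disc $\{|z|\le2\}$. On this disc the immersion is regularly homotopic to $\mathcal E_1$. Hence on the annulus $\{1\le|z|\le2\}$ it is regularly homotopic to $\mathcal E_0$. By the Smale–Hirsch covering homotopy theorem [Hi], this homotopy extends to $M\setminus\{|z|<1\}$. So there is a smooth map $f_0:M\to\mathbb R^d$ that equals $\mathcal E_0$ on the disc and is an immersion away from $z=0$.

Let $\chi$ be a cutoff supported in $\{|z|<2\}$ and equal to $1$ on $\{|z|\le1\}$. For small $\varepsilon>0$, the map
$$f_\varepsilon=f_0+\chi(\mathcal E_\varepsilon-\mathcal E_0)$$
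is an immersion.

On $\{|z|<1\}$, the velocity $h=\partial_\varepsilon f_\varepsilon$ is harmonic and the induced metric is conformal to $|dz|^2$. Hence $(1+\Delta)^jh=h$ there for every integer $j\ge0$. Outside $\{|z|<1/2\}$, all data are smooth and nondegenerate up to $\varepsilon=0$. Therefore
$$
\int\langle(1+\Delta)^kh,h\rangle\le\int\langle(1+\Delta)^{\lceil k\rceil}h,h\rangle\le C
$$
uniformly in $\varepsilon$, and $(f_{1/i})_i$ is a Cauchy sequence.

The metric is smooth and strong on $\mathrm{Imm}^k$ by [BHM, Lemma 3.1(e)], so its distance induces the $H^k$ topology. The only possible limit is therefore $f_0$, which is not an immersion. ∎

## References

- [BBHM] M. Bauer, M. Bruveris, P. Harms, P. W. Michor, *Smooth perturbations of the functional calculus and applications to Riemannian geometry on spaces of metrics*, Comm. Math. Phys. 389 (2022).
- [BCLS] D. Bakry, T. Coulhon, M. Ledoux, L. Saloff-Coste, *Sobolev inequalities in disguise*, Indiana Univ. Math. J. 44 (1995).
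- [BHeM] M. Bauer, P. Heslin, C. Maor, *Completeness and geodesic distance properties for fractional Sobolev metrics on spaces of immersed curves*, J. Geom. Anal. 34 (2024).
- [BHM] M. Bauer, P. Harms, P. W. Michor, *Fractional Sobolev metrics on spaces of immersions*, arXiv:1909.08657.
- [BM] H. Brezis, P. Mironescu, *Gagliardo–Nirenberg, composition and products in fractional Sobolev spaces*, J. Evol. Equ. 1 (2001).
- [BMaM] M. Bauer, C. Maor, P. W. Michor, *Sobolev metrics on spaces of manifold valued curves*, Ann. Sc. Norm. Super. Pisa 24 (2023).
- [BMM] M. Bruveris, P. W. Michor, D. Mumford, *Geodesic completeness for Sobolev metrics on the space of immersed plane curves*, Forum Math. Sigma 2 (2014).
- [BMW] M. Bauer, C. Maor, B. Wirth, *Completeness of reparametrization-invariant Sobolev metrics on the space of surfaces*, arXiv:2512.01566.
- [Br] M. Bruveris, *Completeness properties of Sobolev metrics on the space of curves*, arXiv:1407.0601.
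- [EM] D. Ebin, J. Marsden, *Groups of diffeomorphisms and the motion of an incompressible fluid*, Ann. of Math. 92 (1970).
- [GO] L. Grafakos, S. Oh, *The Kato–Ponce inequality*, Comm. PDE 39 (2014).
- [H1] R. Hamilton, *Three-manifolds with positive Ricci curvature*, J. Differential Geom. 17 (1982).
- [H2] R. Hamilton, *An isoperimetric estimate for the Ricci flow on the two-sphere*, Ann. of Math. Stud. 137 (1995).
- [Hi] M. Hirsch, *Immersions of manifolds*, Trans. Amer. Math. Soc. 93 (1959).
- [HS] D. Hoffman, J. Spruck, *Sobolev and isoperimetric inequalities for Riemannian submanifolds*, Comm. Pure Appl. Math. 27 (1974).
- [IKT] H. Inci, T. Kappeler, P. Topalov, *On the regularity of the composition of diffeomorphisms*, Mem. Amer. Math. Soc. 226 (2013).
- [La] S. Lang, *Fundamentals of Differential Geometry*, Springer, 1999.
- [Mag] F. Maggi, *Sets of Finite Perimeter and Geometric Variational Problems*, Cambridge Univ. Press, 2012.
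- [Mai] L. Maier, *On conformal flexibility of completeness and minimizing geodesics on Hilbert manifolds*, arXiv:2607.24508.
- [MRT] Y. Maeda, S. Rosenberg, F. Torres-Ardila, *The geometry of loop spaces I: $H^s$-Riemannian metrics*, arXiv preprint, May 2014.
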